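\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\sC}{\mathscr{C}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Sing}{\textup{Sing}}
\newcommand{\td}{\textup{td}}
\newcommand{\map}{\dashrightarrow}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Algebraicity of foliations with small singular locus}
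\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J45, 14M22, 32S65, 37F75}

\begin{abstract}
We study holomorphic foliations of rank $r$ whose singular locus has dimension at most $r-2$.
We prove that on a weak Fano manifold every such foliation is algebraically integrable. In fact it is
induced by a flat morphism onto a projective manifold, with rationally connected general fiber.
On an arbitrary projective manifold, we describe those with nef anti-canonical class, and deduce that
every Fano foliation of rank $r$ is singular in dimension at least $r-1$. The bound is sharp in both results.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Positivity of a foliation forces its leaves to contain algebraic subvarieties. This principle goes back to
Miyaoka, and was developed in \cite{bost}, \cite{BM} and \cite{CP19}. Araujo and Druel made it quantitative
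by bounding the algebraic rank of a foliation from below in terms of its anti-canonical class
(\cite[Theorem 1.5]{AD19}). Positivity of the ambient manifold is expected to have a similar effect,
provided that the singularities of the foliation are under control. Touzet conjectured that a regular
foliation on a rationally connected manifold is algebraically integrable. This is known for surfaces, and
for codimension one foliations on threefolds with nef anti-canonical class (\cite{fig}); see \cite{FMST}
for a recent account. In arbitrary dimension, there is the following result of Druel. Recall that a
projective manifold $X$ is \emph{weak Fano} if $-K_X$ is nef and big.

\begin{thm}[{\cite[Theorem 1.2]{druel_wf}}]\label{thm:druel}
A regular foliation on a complex weak Fano manifold is induced by a smooth morphism onto a projective manifold.
\end{thm}

Regular foliations are rare, and one would like to know how singular a foliation on a Fano manifold must be
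in order to have transcendental leaves. Take a foliation by curves on $\bP^{q+1}$ which has isolated
singularities and is not algebraically integrable. Its pull-back under a linear projection
$\bP^{q+r}\map\bP^{q+1}$ has rank $r$, transcendental leaves, and singular locus of dimension $r-1$.
We show that no example on a weak Fano manifold has a smaller singular locus.

\begin{defn}\label{defn:small}
A foliation $\sF$ of rank $r$ on a complex manifold \emph{has small singular locus} if
$$\dim\Sing(\sF)\ \le\ r-2.$$
\end{defn}

Regular foliations have small singular locus. For a foliation of codimension $q$, the condition says that
$\Sing(\sF)$ has codimension at least $q+2$.

\begin{thm}\label{thm:weak_fano}
Let $X$ be a complex weak Fano manifold, and $\sF\subsetneq T_X$ a foliation with small singular locus.
Then $\sF$ is induced by a flat morphism $\pi\colon X\to Y$ onto a projective manifold. The fibers of $\pi$
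are irreducible and normal, the general fiber is rationally connected, and $\Sing(\sF)$ is the critical locus of $\pi$.
\end{thm}

The morphism $\pi$ need not be smooth. For $m\ge 3$, a general divisor of bidegree $(1,2)$ in $\bP^1\times\bP^m$
is a Fano manifold, and its projection to $\bP^1$ induces a singular foliation with small singular locus.

\begin{cor}\label{cor:transcendental}
Let $\sF$ be a foliation of rank $r$ on a complex weak Fano manifold. If $\sF$ is not algebraically
integrable, then $\dim\Sing(\sF)\ge r-1$.
\end{cor}

In Picard number one, Corollary~\ref{cor:transcendental} follows from Bott's vanishing theorem
(\cite{bott}), because the determinant of the normal sheaf is then ample. In general this determinant is
not a priori nef, and it could be negative on curves through the singular locus.

\medskip

Our second result concerns positivity of the foliation itself, on an arbitrary projective manifold.

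\begin{thm}\label{thm:nef}
Let $X$ be a complex projective manifold, and $\sF\subsetneq T_X$ a foliation with small singular locus.
Suppose that $-K_\sF$ is nef. Then there is a locally trivial fibration $\pi\colon X\to Y$ with rationally
connected fibers, possibly points, and a foliation $\sG$ on $Y$ with $K_\sG\equiv 0$ such that $\sF=\pi^{-1}\sG$.
Moreover, $-K_\sF$ is not big.
\end{thm}

This applies in particular to Fano foliations, that is, those with $-K_\sF$ ample.

\begin{cor}\label{cor:fano}
Let $\sF\subsetneq T_X$ be a foliation of rank $r$ on a complex projective manifold.
If $-K_\sF$ is nef and big, then $\dim\Sing(\sF)\ge r-1$.
\end{cor}

Linear projections of $\bP^n$ attain this bound. Corollary~\ref{cor:fano} was proved for codimension one foliations
in \cite[Theorem 1.5]{AD14}. In higher codimension, Druel proved that $\Sing(\sF)\neq\emptyset$
(\cite[Theorem 1.1]{druel_nef}). Theorem~\ref{thm:nef} is due to Ou when $\sF$ is regular or has a compact leaf
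(\cite[Theorem 1.1]{ou}), and our proof is a reduction to the latter case.

\medskip

To prove these results we need to follow the leaves through the singular locus. The following
local statement makes this possible.

\begin{thm}\label{thm:local}
Let $\sF$ be a foliation of codimension $q$ with small singular locus on a complex manifold $X$.
Then every point of $X$ has a neighborhood $U$ with a holomorphic map $f\colon U\to\bC^q$ such that
$\sF_{|U}=\ker df$ and the critical locus of $f$ is $\Sing(\sF)\cap U$.
\end{thm}

Malgrange proved this for $q=1$ in \cite{mal1}, and for foliations with locally free conormal sheaf in \cite{mal2}.
We make no assumption on the conormal sheaf. Our argument uses the graph of the foliation, as do the
algebraicity criteria of \cite{bost} and \cite{BM}, but extends it across the singular locus by a theorem of Rothstein.

The proof of Theorem~\ref{thm:weak_fano} follows the plan of \cite{druel_wf}: show that the determinant of the
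normal sheaf is nef, then apply Bott's vanishing and the base-point-free theorem. The main difficulty is the first step.
We deal with it by moving a minimal rational curve off the singular locus, and then deforming it along the leaves.
We do not settle Touzet's conjecture for general rationally connected manifolds; see Question~\ref{question}.

\medskip

\noindent{\bf Notation and conventions.}
The ground field is $\bC$. Manifolds are connected, varieties are irreducible, and $\dim\emptyset=-1$.
We write $\bD^k_a\subset\bC^k$ for the open polydisc of radius $a$ centered at the origin.
A dominant rational map is \emph{almost proper} if it restricts to a proper morphism between dense open subsets.

\section{Foliations}

\subsection{Basic notions}

Let $X$ be a complex manifold of dimension $n$.

\begin{defn}
A \emph{foliation} on $X$ is a saturated coherent subsheaf $\sF\subset T_X$ that is stable under the Lie bracket.
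We write $r$ for its rank and $q=n-r$ for its codimension. The foliation called $\sF$ is always assumed to have
$r\ge1$ and $q\ge 1$. Its \emph{singular locus} $\Sing(\sF)$ is the set of points where $T_X/\sF$ is not locally free.
Its \emph{normal sheaf} is $\sN_\sF=(T_X/\sF)^{**}$, and its \emph{canonical class} is given by $\sO_X(-K_\sF)\cong\det(\sF)$.
We set
$$N_\sF:=K_\sF-K_X,\qquad\text{so that}\qquad \sO_X(N_\sF)\cong\det(\sN_\sF).$$
A local generator of $\det(\sN_\sF^*)\subset\Omega^q_X$ is a $q$-form with kernel $\sF$ and zero set $\Sing(\sF)$.
This set has codimension at least $2$.
\end{defn}

\begin{say}[The graph]\label{graph}
Set $X^\circ=X\setminus\Sing(\sF)$. Near $x_0\in X^\circ$, the foliation is given by a submersion $\tau$ to $\bC^q$.
The germ of $\{\tau(x)=\tau(y)\}$ at $(x_0,x_0)$ does not depend on $\tau$. These germs glue to a closed submanifold
$\Gamma^\circ$, of pure dimension $n+r$, of a neighborhood of the diagonal in $X^\circ\times X^\circ$.
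After shrinking this neighborhood, both projections $p_1,p_2\colon\Gamma^\circ\to X^\circ$ are submersions, and
$$\sF_x\oplus\sF_y\subset T_{(x,y)}\Gamma^\circ\qquad\text{for all }(x,y)\in\Gamma^\circ.$$
The normal bundle of the diagonal in $\Gamma^\circ$ is $\sF_{|X^\circ}$.
\end{say}

\begin{say}[{The algebraic part and the family of leaves \cite[Section 2]{AD19}}]\label{algebraic_part}
Suppose that $X$ is projective. There is a dominant rational map $\varphi\colon X\map T$ with connected fibers and a
purely transcendental foliation $\sF_T$ on $T$ such that $\sF=\varphi^{-1}\sF_T$. Here \emph{purely transcendental} means that no
positive-dimensional subvariety through a very general point is tangent to $\sF_T$. The foliation $\sF^a\subset\sF$
induced by $\varphi$ is the \emph{algebraic part} of $\sF$. We call $\sF$ \emph{algebraically integrable} if $\sF=\sF^a$.
Every algebraically integrable subfoliation of $\sF$ is contained in $\sF^a$.

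Let $\sG$ be an algebraically integrable foliation of rank $s\ge 1$ on $X$. The closures of its general leaves are
parametrized by the general points of a closed subvariety $Y'$ of the Chow variety of $X$. Normalizing $Y'$ and the universal cycle gives
the \emph{family of leaves}
$$Y\xleftarrow{\ \pi\ }Z\xrightarrow{\ \nu\ }X.$$
The morphism $\nu$ is birational, $Z\to Y'\times X$ is finite, and the fibers of $\pi$ are connected of pure dimension $s$.
\end{say}

\subsection{Local first integrals}

We will use the following classical extension theorem.

\begin{thm}[{Rothstein \cite{rothstein}; see \cite[Chapter 2]{siu}}]\label{thm:rothstein}
Let $D\subset\bC^k$ be a domain, $D'\subset D$ a nonempty open subset, and $0<a<b$. Every analytic subset of pure dimension $k+1$ of
$$\big(D\times(\bD_b^l\setminus\overline{\bD}{}^l_a)\big)\ \cup\ \big(D'\times\bD^l_b\big)$$
is the restriction of an analytic subset of $D\times\bD^l_b$ of pure dimension $k+1$.
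\end{thm}

Take $D=P\times\bD^1_b$ and $D'=P\times(\bD^1_b\setminus\overline{\bD}{}^1_a)$, where $P$ is a polydisc of dimension $p$.
We find that, for $m\ge2$, analytic subsets of $P\times(\bD^m_b\setminus\overline{\bD}{}^m_a)$ of pure dimension $p+2$ extend to $P\times\bD^m_b$.

The next lemma is a form of purity of the ramification locus. The proof is Zariski's argument with derivations (see \cite{lipman}).

\begin{lemma}\label{lemma:purity}
Let $Z$ be a normal complex space of pure dimension $d$, and $\psi\colon Z\to\bC^d$ a holomorphic map. If $\psi$ is a local
biholomorphism outside an analytic subset of codimension at least $2$, then it is a local biholomorphism everywhere.
\end{lemma}

\begin{proof}
The coordinate vector fields of $\bC^d$ lift to $Z$ away from that subset. Since $Z$ is normal, the lifts extend to commuting
derivations $\xi_1,\dots,\xi_d$ of $\sO_Z$ with $\xi_i(\psi_j)=\delta_{ij}$. For $z\in Z$, the formula
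$h\mapsto\sum_\alpha(\xi^\alpha h)(z)\,w^\alpha/\alpha!$ defines a local homomorphism
$\widehat{\sO}_{Z,z}\to\bC[[w_1,\dots,w_d]]$. It sends $\psi_i-\psi_i(z)$ to $w_i$, so it is surjective.
As $\widehat{\sO}_{Z,z}$ is a domain of dimension $d$, it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
At regular points this is the theorem of Frobenius. So we may assume that $X$ is a polydisc in $\bC^n$ and
that the given point is $0\in S:=\Sing(\sF)$. Then $r\ge 2$.

\medskip
\noindent\textbf{Step 1}. We extend the graph to a neighborhood of $(0,0)$.

Since $\dim S\le r-2$, there are linear coordinates $\bC^n=\bC^{r-2}\times\bC^{q+2}$ such that $0$ is isolated in
$S\cap(\{0\}\times\bC^{q+2})$. Hence we can choose $0<a<b$ and then $\delta>0$ such that
$$U:=\bD^{r-2}_\delta\times\bD^{q+2}_b\ \Subset\ X\qquad\text{and}\qquad
A:=\bD^{r-2}_\delta\times\big(\bD^{q+2}_b\setminus\overline{\bD}{}^{q+2}_a\big)\ \Subset\ X\setminus S.$$
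For small $\varepsilon>0$, we view $U\times\bD^n_\varepsilon$ as an open subset of $X\times X$ through $(x,w)\mapsto(x,x+w)$.
If $\varepsilon$ is small enough, then $\Gamma^\circ\cap(A\times\bD^n_\varepsilon)$ is a closed submanifold of $A\times\bD^n_\varepsilon$.
Its dimension is $n+r=p+2$, where $p=n+r-2$ is the dimension of $P=\bD^{r-2}_\delta\times\bD^n_\varepsilon$.
By Theorem~\ref{thm:rothstein}, it extends to an analytic subset
$$\Gamma\subset U\times\bD^n_\varepsilon$$
of pure dimension $n+r$. We may assume that every irreducible component of $\Gamma$ meets $A\times\bD^n_\varepsilon$.
By the identity principle, $\Gamma$ contains the diagonal $\Delta=U\times\{0\}$, and the vector fields $(v,0)$ and $(0,v)$ on $X\times X$
are tangent to $\Gamma$ for all $v\in H^0(X,\sF)$. These sections $v$ generate $\sF$, since $X$ is Stein.

\medskip
\noindent\textbf{Step 2}. Let $B\subset\Gamma$ be the set of points where $\Gamma$ is singular, or where $p_1$ or $p_2$ is not a submersion.
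We show that $B$ has codimension at least $2$ in $\Gamma$ near $(0,0)$.

The set $B$ is analytic: it is the locus where, for $i=1$ or $i=2$, the kernel of $dp_i$ on the Zariski tangent space of $\Gamma$ has dimension greater than $r$.
It does not meet $A\times\bD^n_\varepsilon$. Thus $B\cap\Delta$ is an analytic subset of $U$ contained in
$\bD^{r-2}_\delta\times\overline{\bD}{}^{q+2}_a$. Its fibers over $\bD^{r-2}_\delta$ are compact analytic subsets of a polydisc, hence finite.
So $\dim(B\cap\Delta)\le r-2$. Since $\Delta$ is cut out by $n$ equations, there is a neighborhood $\Omega$ of $(0,0)$ such that
$$\dim(B\cap\Omega)\ \le\ n+r-2\ =\ \dim\Gamma-2.$$

\medskip
\noindent\textbf{Step 3}. We construct $f$.

The set $\Gamma\cap(\{0\}\times X)$ has dimension at least $r>\dim S$ at $(0,0)$. So there is a point $(0,y_0)\in\Gamma\cap\Omega$ with $y_0\notin S$.
Choose coordinates $(u,\tau)\in\bC^r\times\bC^q$ near $y_0$ with $\sF=\ker d\tau$. On a neighborhood of $(0,y_0)$ in $\Gamma$, consider the map
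$$\psi(x,y)=(x,u(y))\in\bC^n\times\bC^r.$$
At a point outside $B$, the kernel of $dp_1$ has dimension $r$ and contains $0\oplus\sF_y$, so it equals $0\oplus\sF_y$.
Hence $\psi$ is a local biholomorphism outside $B$. By Step 2 and Lemma~\ref{lemma:purity}, it induces a local biholomorphism on the normalization.
Therefore some local branch of $\Gamma$ at $(0,y_0)$ is the graph $\{\tau=g(x,u)\}$ of a holomorphic map $g$, defined near $(0,u(y_0))$.

The vector fields $(0,v)$ are tangent to this branch, so $g(x,u)=f(x)$ does not depend on $u$. The vector fields $(v,0)$ are also
tangent to it, so $\sF\subset\ker df$. Finally, $p_2$ is a submersion outside $B$, so $df$ has rank $q$ outside a set of codimension at least $2$.
It follows that $df_1\wedge\dots\wedge df_q$ is a section of the line bundle $\det(\sN^*_\sF)$ with no zeros in codimension $1$.
It is therefore a generator, and the theorem follows.
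\end{proof}

\begin{rem}\label{rem:CLN}
A nonempty critical locus of a map $\bC^n\supset U\to\bC^q$ has dimension at least $q-1$, being determinantal. So a foliation with
small singular locus and $r\le q$ is regular. For $r=q=2$, this answers a question of Cerveau and Lins Neto (\cite{CLN}):
a foliation of codimension two on $\bC^4$ cannot have an isolated singularity.
\end{rem}

\subsection{Subvarieties and Bott's vanishing}

In this subsection and the next, $\sF$ is a foliation with small singular locus on a projective manifold $X$.

\begin{defn}
A holomorphic map $f\colon U\to\bC^q$ on an open subset of $X$ is \emph{adapted} if $df_1\wedge\dots\wedge df_q$ generates $\det(\sN_\sF^*)$ on $U$.
\end{defn}

By Theorem~\ref{thm:local}, adapted maps exist near every point. Each component of a fiber of an adapted map has dimension at least $r$, and the fiber
is smooth of dimension $r$ outside $\Sing(\sF)$. Hence the scheme-theoretic fibers are complete intersections of dimension $r$ that are
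regular in codimension $1$. In particular, they are normal.

\begin{lemma}\label{lemma:factor}
Let $f$ be adapted near $x$, and let $h\in\sO_{X,x}$ be a holomorphic germ annihilated by $\sF$. Then $h=g\circ f$ for some $g\in\sO_{\bC^q,f(x)}$.
\end{lemma}

\begin{proof}
Assume that $f(x)=0$, and choose $u=(u_1,\dots,u_r)$ such that $(f,u)\colon(X,x)\to(\bC^n,0)$ is finite. Let $Q$ be the minimal polynomial of
$h$ over $\sO_{\bC^n,0}$; it is monic and irreducible. The meromorphic vector field lifting $\partial/\partial u_i$ annihilates $h$, so
$(\partial Q/\partial u_i)(h)=0$. Since $\partial Q/\partial u_i$ has smaller degree than $Q$, it is zero. Thus $Q$ has coefficients in $\sO_{\bC^q,0}$.
Pick $y\in f^{-1}(0)\setminus\Sing(\sF)$ close to $x$, and a local section $\sigma$ of $f$ with $\sigma(0)=y$.
Then $h\circ\sigma\in\sO_{\bC^q,0}$ is a root of $Q$, so $Q$ has degree $1$.
\end{proof}

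By Lemma~\ref{lemma:factor}, two adapted maps differ locally by a biholomorphism of the target. So the forms $df_1,\dots,df_q$ generate
a well defined subsheaf $\sC\subset\Omega^1_X$. It is locally free of rank $q$, and $\det(\sC)\cong\sO_X(-N_\sF)$.

\begin{defn}
An analytic subset $V\subset X$ is \emph{tangent} to $\sF$ if every adapted map is locally constant on $V$.
For a subvariety $V\subset X$, with resolution $\mu\colon\widehat V\to V$, we denote by $t(V)$ the generic rank of
$\mu^*\sC\to\Omega^1_{\widehat V}$. It is the generic rank of adapted maps on $V$, and $t(V)\le q$.
\end{defn}

Both notions make sense when $V\subset\Sing(\sF)$. Bott's argument (\cite{bott}) now applies to every subvariety.

\begin{lemma}\label{lemma:bott}
For every subvariety $V\subset X$, we have $(\mu^*N_\sF)^{t(V)+1}\equiv0$ on $\widehat V$.
\end{lemma}

\begin{proof}
Cover $X$ by domains of adapted maps. The transition functions $h_{\alpha\beta}$ of $\det(\sC)$ are locally functions of an adapted map,
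so the forms $d\log h_{\alpha\beta}$ are sections of $\sC$. Their pull-backs represent a nonzero multiple of $c_1(\mu^*N_\sF)$ in
$H^1(\widehat V,\Omega^1_{\widehat V})$, and lie in a subsheaf of rank $t=t(V)$. The $(t+1)$-st cup power of this
\v{C}ech cocycle, with values in $\Omega^{t+1}_{\widehat V}$, is therefore zero.
\end{proof}

\begin{cor}\label{cor:negative}
Let $P\subset X$ be a closed algebraic subset on which $-N_\sF$ is ample.
\begin{enumerate}
\item The restriction to $P$ of any adapted map has discrete fibers.
\item Every uniruled subvariety $V\subset P$ has dimension at most $q-1$.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma~\ref{lemma:bott}, we have $t(V)=\dim V$ for every subvariety $V\subset P$.

Let $P'$ be the set of points $x\in P$ that are not isolated in $P\cap f^{-1}(f(x))$, where $f$ is adapted near $x$.
This condition does not depend on $f$. By semicontinuity of fiber dimension $P'$ is analytic, hence algebraic.
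The positive-dimensional components of the fibers of $f_{|P}$ are contained in $P'$. So any irreducible component $V$ of $P'$
would satisfy $t(V)<\dim V$. Thus $P'=\emptyset$, which proves (1).

Let $V\subset P$ be uniruled, and suppose that $\dim V=q$. Then $\det(\mu^*\sC)\to\Omega^q_{\widehat V}$ is nonzero, so
$K_{\widehat V}+\mu^*N_\sF$ is effective. But a general member $C$ of a covering family of rational curves on $\widehat V$ has
$K_{\widehat V}\cdot C<0$ and $\mu^*N_\sF\cdot C\le0$. This contradiction proves (2).
\end{proof}

\subsection{Algebraically integrable foliations}

\begin{lemma}\label{lemma:limits}
Let $\sG\subset\sF$ be an algebraically integrable foliation of rank $s\ge1$, with family of leaves as in Paragraph~\ref{algebraic_part}.
Then $\nu(\pi^{-1}(y))$ is tangent to $\sF$ for every $y\in Y$.
\end{lemma}

\begin{proof}
Let $f$ be adapted on $U$. The fibers of the map $(\pi,f\circ\nu)$ on $\nu^{-1}(U)$ have dimension $s$ at a dense set of points, hence dimension at
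least $s$ at every point. Since $\pi^{-1}(y)$ has pure dimension $s$, the map $f\circ\nu$ is constant near every smooth point of
$\pi^{-1}(y)_{\textup{red}}\cap\nu^{-1}(U)$. The lemma follows, since $\nu$ is finite on $\pi^{-1}(y)$.
\end{proof}

\begin{prop}\label{prop:morphism}
Suppose that $\sF$ is algebraically integrable. Then $\sF$ is induced by an equidimensional morphism $\pi\colon X\to Y$ onto a
normal projective variety. If the general fiber $F$ has $\chi(\sO_F)=1$, then $Y$ is smooth, $\pi$ is flat with irreducible normal fibers,
and $\Sing(\sF)$ is the critical locus of $\pi$.
\end{prop}

\begin{proof}
Consider the family of leaves of $\sF$, and let $\Lambda$ be the support of a cycle parametrized by $Y'$.
It is connected, of pure dimension $r$, and tangent to $\sF$ by Lemma~\ref{lemma:limits}. The fibers of adapted maps are locally irreducible of dimension $r$.
So near each of its points $\Lambda$ coincides with such a fiber. In particular $\Lambda$ is normal and irreducible, and two such supports are either disjoint or equal.
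All cycles in $Y'$ have the same degree, so only one of them passes through a given point of $X$.
Thus $\nu$ is finite and birational, hence an isomorphism. This gives $\pi\colon X\to Y$.

Suppose that $\chi(\sO_F)=1$. Let $y\in Y$, and write the corresponding cycle as $m\Lambda$, so that $[F]=m[\Lambda]$ in homology.
Both $F$ and $\Lambda$ are regularly embedded in $X$, and their conormal bundles are restrictions of $\sC$. By the Riemann--Roch theorem
(\cite[Corollary 18.3.1]{fulton}),
$$1=\chi(\sO_F)=\int_{[F]}\frac{\td(T_X)}{\td(\sC^*)}=m\int_{[\Lambda]}\frac{\td(T_X)}{\td(\sC^*)}=m\,\chi(\sO_\Lambda).$$
Hence $m=1$. Let $x\in\Lambda\setminus\Sing(\sF)$, and let $\Sigma$ be a small $q$-dimensional polydisc transverse to $\Lambda$ at $x$.
The fibers of $\pi$ close to $\Lambda$ meet $\Sigma$ in exactly one point, because $m=1$. So $(\Sigma,x)\to(Y,y)$ is finite of degree $1$.
Since $Y$ is normal, it is an isomorphism.

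Thus $Y$ is smooth, and $\pi$ is a submersion outside $\Sing(\sF)$. It follows that $\pi$ is adapted in local coordinates on $Y$.
Its fibers are therefore normal, and its critical locus is $\Sing(\sF)$. Finally, an equidimensional morphism between manifolds is flat.
\end{proof}

\section{Algebraicity of foliations on weak Fano manifolds}

The following result holds on any projective manifold.

\begin{thm}\label{thm:ray}
Let $X$ be a projective manifold, and $\sF$ a foliation on $X$ with small singular locus. Let $R$ be an extremal ray of $X$ which is
spanned by a rational curve and admits a contraction $\varphi_R$. If $K_X\cdot R\le0$, then $N_\sF\cdot R\ge 0$.
\end{thm}

\begin{proof}
Suppose that $N_\sF\cdot R<0$. Then $-N_\sF$ is ample on the fibers of $\varphi_R$, so Corollary~\ref{cor:negative} applies to them.

\medskip
\noindent\textbf{Step 1}. We show that $R$ is spanned by a rational curve disjoint from $\Sing(\sF)$.

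We may assume that $\Sing(\sF)\ne\emptyset$. Fix an ample divisor, and let $\ell$ be a rational curve of minimal degree with $[\ell]\in R$.
Let $\cH$ be an irreducible component of the space of rational curves on $X$ containing $[\ell]$. By \cite[II.1.2 and II.2.14]{kollar},
$\cH$ is proper and
\begin{equation}\label{eq:dimH}
\dim\cH\ \ge\ -K_X\cdot\ell+n-3\ \ge\ n-3.
\end{equation}
Let $x\in X$ lie on some member of $\cH$. Denote by $\cH_x\subset\cH$ the set of members through $x$, and by $V_x$ their union.
By bend-and-break (\cite[II.5.5]{kollar}), only finitely many members of $\cH$ join two distinct points. So $\dim\cH_x\le\dim V_x-1$.
The irreducible components of $V_x$ are uniruled and lie in a fiber of $\varphi_R$. By Corollary~\ref{cor:negative}(2), we get $\dim\cH_x\le q-2$.
Hence the members of $\cH$ meeting $\Sing(\sF)$ form a subset of dimension at most
$$(r-2)+(q-2)=n-4.$$
Comparing with \eqref{eq:dimH}, we may assume that $\ell\cap\Sing(\sF)=\emptyset$.

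\medskip
\noindent\textbf{Step 2}. We deform $\ell$ along the leaves, keeping one point fixed.

Let $g\colon\bP^1\to X^\circ$ be the normalization of $\ell$. Then
$$d:=\deg g^*\sF=-K_X\cdot\ell-N_\sF\cdot\ell>0.$$
With the notation of Paragraph~\ref{graph}, set
$$W=\big\{(z,y)\in\bP^1\times X^\circ\ \big|\ (g(z),y)\in\Gamma^\circ\big\}.$$
The projection $W\to\bP^1$ is a submersion of complex manifolds of relative dimension $r$. The graph of $g$ is a section, with normal bundle $g^*\sF$.
Near this section, the space of compact submanifolds of $W$ is the zero set of a holomorphic map from an open subset of $H^0(\bP^1,g^*\sF)$ to
$H^1(\bP^1,g^*\sF)$ (\cite{namba}). So it has dimension at least $\chi(\bP^1,g^*\sF)=d+r$. Small deformations of a section are sections, and
fixing the value at $0\in\bP^1$ imposes at most $r$ conditions. Since $d>0$, there is a non-constant holomorphic family of maps
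$g_s\colon\bP^1\to X$, parametrized by a disc, such that
$$g_0=g,\qquad g_s(0)=g(0),\qquad (g(z),g_s(z))\in\Gamma^\circ\quad\text{for all }s\text{ and }z.$$

The curves $g_s(\bP^1)$ have class in $R$ and pass through $g(0)$. So they all lie in one fiber $P$ of $\varphi_R$.
Choose $z\in\bP^1$ such that $s\mapsto g_s(z)$ is not constant. This is a germ of curve in $P$, and by the definition of $\Gamma^\circ$ an adapted
map near $g(z)$ is constant on it. This contradicts Corollary~\ref{cor:negative}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak_fano}]
Since $-K_X$ is nef and big, there is an effective $\bQ$-divisor $\Theta$ such that $(X,\Theta)$ is klt and $-(K_X+\Theta)$ is ample.
By the cone and base-point-free theorems (\cite[Theorems 3.3 and 3.7]{KM}), the Mori cone of $X$ is generated by finitely many extremal rays.
Each of them is spanned by a rational curve and can be contracted, and every nef divisor on $X$ is semi-ample.

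By Theorem~\ref{thm:ray}, $N_\sF$ is nef. So there is a morphism $\varphi\colon X\to T$ with connected fibers onto a normal projective variety such that
$N_\sF$ is $\bQ$-linearly equivalent to the pull-back of an ample $\bQ$-divisor. Lemma~\ref{lemma:bott} gives $N_\sF^{q+1}\equiv0$, and hence
$$\dim T\le q.$$

Let $F$ be a general fiber of $\varphi$. It has dimension at least $r\ge 1$, and $-K_F$ is nef and big. So $F$ is rationally connected (\cite{zhang}).
Let $h\colon\bP^1\to F$ be a very free rational curve through a general point $x\in F$. We may assume that $x\notin\Sing(\sF)$. In the exact sequence
$$0\to\sO_{\bP^1}^{\oplus\dim T}\to h^*\Omega^1_X\to h^*\Omega^1_F\to0,$$
every nonzero subsheaf of $h^*\Omega^1_F$ has negative degree. The map $h^*\sC\to h^*\Omega^1_X$ is injective, and $h^*\sC$ has rank $q$ and degree $0$.
The kernel of $h^*\sC\to h^*\Omega^1_F$ is a subsheaf of a trivial bundle, so its degree is at most $0$. The image then has nonnegative degree, and must be zero.
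It follows that $\dim T=q$ and $\sF_x=T_xF$.

Thus $\sF$ is induced by $\varphi$. It is algebraically integrable, and its general leaf $F$ is rationally connected.
In particular $\chi(\sO_F)=1$, and Proposition~\ref{prop:morphism} gives the remaining assertions.
\end{proof}

\begin{rem}
If $r\le q$, then the morphism of Theorem~\ref{thm:weak_fano} is smooth, by Remark~\ref{rem:CLN}.
\end{rem}

\section{Bounding the singular locus of Fano foliations}

The algebraic part of a foliation with small singular locus need not itself have small singular locus. We show that it nevertheless has compact leaves.
For regular foliations, the idea of passing to such a subfoliation comes from \cite{druel_nef}.

\begin{prop}\label{prop:almost_proper}
Let $X$ be a projective manifold, and $\sF$ a foliation on $X$ with small singular locus. Then $\sF^a$ is induced by an almost proper map.
\end{prop}

\begin{proof}
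We may assume that $\sF^a\ne0$. Consider its family of leaves, and declare two points of $X$ equivalent if they can be joined by a connected chain
of sets $\nu(\pi^{-1}(y))$ with $y\in Y$. By Campana's quotient theorem (\cite{campana}; see also \cite[IV.4.16]{kollar}), there is an almost proper map
$\psi\colon X\map T$ with connected fibers whose very general fiber $M$ is an equivalence class. The foliation induced by $\psi$ contains $\sF^a$.
It suffices to show that $M$ is tangent to $\sF$, for then this foliation is also contained in $\sF^a$.

Fix finitely many adapted maps $f_\alpha\colon U_\alpha\to\bC^q$ whose domains cover $X$. Call a connected component of a fiber of some $f_\alpha$ a \emph{plaque}.
By Lemma~\ref{lemma:factor}, each $f_\beta$ is locally constant on every plaque. So a plaque meets at most countably many others.
Fix $x\in M$, and let $L$ be the union of the plaques that can be reached from $x$ by a finite chain of plaques. It is a countable union of plaques.
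Any connected analytic set that is tangent to $\sF$ and meets $L$ is contained in $L$. Hence $M\subset L$ by Lemma~\ref{lemma:limits}.
So $f_\alpha$ takes at most countably many values on $M\cap U_\alpha$, and is therefore locally constant there.
\end{proof}

We also need the following form of weak positivity; compare \cite[Lemma 2.14]{AD19}. Given a dominant rational map $X\map T$ with connected fibers, a
\emph{neat model} consists of a birational morphism $\mu\colon\widehat X\to X$ and a morphism $p\colon\widehat X\to\widehat T$ birational to the given map,
where $\widehat X$ and $\widehat T$ are projective manifolds and every $p$-exceptional divisor is $\mu$-exceptional. We also require $p$ to be smooth outside
a simple normal crossing divisor with simple normal crossing preimage. Neat models exist by flattening and resolution of singularities.

\begin{lemma}\label{lemma:weak_positivity}
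Let $X$ be a projective manifold, and $\sG$ the foliation induced by an almost proper map with connected general fiber $M$.
Let $A$ be an ample $\bQ$-divisor on $X$. If $K_M+A_{|M}$ is pseudo-effective, then so is $K_\sG+A$.
\end{lemma}

\begin{proof}
Take a neat model. Set $\Theta=\frac1m\mu^*A_m$, where $m$ is sufficiently large and divisible and $A_m\in|mA|$ is general.
Then $(\widehat X,\Theta)$ is log smooth and klt, and $K_{\widehat X}+\Theta$ is pseudo-effective on the general fiber of $p$.
Under these assumptions, \cite[Theorem 2.11]{CP15} says that $K_{\widehat X/\widehat T}-R(p)+\Theta$ is pseudo-effective, where $R(p)$ is the
ramification divisor of $p$ (see also the proof of \cite[Theorem 3.4]{CP19}). By \cite[Paragraph 2.6]{AD19}, the push-forward of this divisor to $X$ is
$\bQ$-linearly equivalent to $K_\sG+A$.
\end{proof}

Finally, we recall what is known in the presence of a compact leaf.

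\begin{thm}[{\cite[Theorem 1.1]{druel_nef}, \cite[Theorem 1.1]{ou}}]\label{thm:compact_leaf}
Let $X$ be a projective manifold, and $0\ne\sG\subsetneq T_X$ a foliation with a compact leaf. Suppose that $-K_\sG$ is nef. Then $-K_\sG$ is not big.
Moreover, $\sG$ is the pull-back of a foliation with numerically trivial canonical class under a locally trivial fibration with rationally connected fibers.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
\

\medskip
\noindent\textbf{Step 1}. We show that $K_\sF-K_{\sF^a}$ is pseudo-effective.

Take a neat model of the map defining $\sF^a$, and let $\sF_{\widehat T}$ be the purely transcendental foliation on $\widehat T$ whose pull-back is $\sF$.
Its canonical class is pseudo-effective, by the theorem of Campana and P\u{a}un (\cite[Theorem 1.1]{CP19}; see \cite[Theorem 2.19]{AD19}).
Outside a subset of codimension at least $2$ in $X$, the differential of $p\circ\mu^{-1}$ maps $\sF/\sF^a$ injectively to the pull-back of $\sF_{\widehat T}$,
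which has the same rank. Taking determinants, we get
$$K_\sF-K_{\sF^a}\ \sim\ \mu_*p^*K_{\sF_{\widehat T}}+E$$
for some effective divisor $E$. This proves the claim.

If $\sF^a=0$, then $K_\sF$ is pseudo-effective and $-K_\sF$ is nef. So $K_\sF\equiv0$, and the theorem holds with $Y=X$. From now on we assume that $\sF^a\ne0$.

\medskip
\noindent\textbf{Step 2}. We show that $K_\sF\equiv K_{\sF^a}$.

By Proposition~\ref{prop:almost_proper}, $\sF^a$ is induced by an almost proper map. Let $M$ be a general fiber; it is a compact leaf of $\sF^a$.
Near $M$ the map is smooth, and $\sF$ is the pull-back of a regular foliation. So $\sF/\sF^a$ is trivial on $M$, and ${K_\sF}_{|M}\sim K_M$.

Let $H$ be an ample divisor, and $\varepsilon>0$ a rational number. Then $A=-K_\sF+\varepsilon H$ is ample, and $K_M+A_{|M}\sim_\bQ\varepsilon H_{|M}$.
By Lemma~\ref{lemma:weak_positivity}, $K_{\sF^a}-K_\sF+\varepsilon H$ is pseudo-effective. Letting $\varepsilon$ tend to $0$, we see that
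$K_{\sF^a}-K_\sF$ is pseudo-effective. Together with Step 1, this gives $K_\sF\equiv K_{\sF^a}$.

\medskip
\noindent\textbf{Step 3}. By Step 2, Theorem~\ref{thm:compact_leaf} applies to $\sF^a$. So $-K_\sF\equiv-K_{\sF^a}$ is not big. Moreover, there is a locally trivial
fibration $\pi\colon X\to Y$ with rationally connected fibers such that $T_{X/Y}\subset\sF^a$ and $K_{\sF^a}\equiv K_{X/Y}$.
Since $T_{X/Y}\subset\sF$, we have $\sF=\pi^{-1}\sG$ for a foliation $\sG$ on $Y$ (\cite[Lemma 6.7]{AD13}). As $\pi$ is smooth,
$$\pi^*K_\sG\ \sim\ K_\sF-K_{X/Y}\ \equiv\ 0.$$
Hence $K_\sG\equiv0$.
\end{proof}

\begin{ques}\label{question}
Does Theorem~\ref{thm:weak_fano} hold for manifolds of Fano type? Its proof goes through as soon as $N_\sF$ is nef. By Theorem~\ref{thm:ray},
what is missing is the inequality $N_\sF\cdot R\ge0$ for extremal rays $R$ with $K_X\cdot R>0$.
\end{ques}

\begin{thebibliography}{FMST26}

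\bibitem[AD13]{AD13} C.~Araujo and S.~Druel, \emph{On Fano foliations}, Adv. Math. \textbf{238} (2013), 70--118.

\bibitem[AD14]{AD14} C.~Araujo and S.~Druel, \emph{On codimension 1 del Pezzo foliations on varieties with mild singularities}, Math. Ann. \textbf{360} (2014), 769--798.

\bibitem[AD19]{AD19} C.~Araujo and S.~Druel, \emph{Characterization of generic projective space bundles and algebraicity of foliations}, Comment. Math. Helv. \textbf{94} (2019).

\bibitem[BM16]{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, Foliation theory in algebraic geometry, Simons Symp., Springer, 2016.

\bibitem[Bos01]{bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem[Bot70]{bott} R.~Bott, \emph{On a topological obstruction to integrability}, Global Analysis, Proc. Sympos. Pure Math., vol.~16, Amer. Math. Soc., 1970.

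\bibitem[Cam81]{campana} F.~Campana, \emph{Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. \textbf{63} (1981), 187--223.

\bibitem[CLN19]{CLN} D.~Cerveau and A.~Lins Neto, \emph{Codimension two holomorphic foliations}, J. Differential Geom. \textbf{113} (2019); arXiv:1605.09709.

\bibitem[CP15]{CP15} F.~Campana and M.~P\u{a}un, \emph{Orbifold generic semi-positivity: an application to families of canonically polarized manifolds}, Ann. Inst. Fourier \textbf{65} (2015), 835--861.

\bibitem[CP19]{CP19} F.~Campana and M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem[Dru17a]{druel_nef} S.~Druel, \emph{On foliations with nef anti-canonical bundle}, Trans. Amer. Math. Soc. \textbf{369} (2017); arXiv:1507.01348.

\bibitem[Dru17b]{druel_wf} S.~Druel, \emph{Regular foliations on weak Fano manifolds}, Ann. Fac. Sci. Toulouse Math. \textbf{26} (2017); arXiv:1510.04732.

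\bibitem[Fig21]{fig} J.~P.~Figueredo, \emph{Codimension one regular foliations on rationally connected threefolds}, arXiv:2110.09617.

\bibitem[FMST26]{FMST} T.~Fassarella, W.~Mendson, J.~P.~dos Santos and F.~Touzet, \emph{Foliations with small singular set in arbitrary characteristic}, arXiv:2607.18571.

\bibitem[Ful98]{fulton} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol96]{kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Lip65]{lipman} J.~Lipman, \emph{Free derivation modules on algebraic varieties}, Amer. J. Math. \textbf{87} (1965), 874--898.

\bibitem[Mal76]{mal1} B.~Malgrange, \emph{Frobenius avec singularit\'es, 1. Codimension un}, Publ. Math. IH\'ES \textbf{46} (1976), 163--173.

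\bibitem[Mal77]{mal2} B.~Malgrange, \emph{Frobenius avec singularit\'es, 2. Le cas g\'en\'eral}, Invent. Math. \textbf{39} (1977), 67--89.

\bibitem[Nam72]{namba} M.~Namba, \emph{On maximal families of compact complex submanifolds of complex manifolds}, T\^ohoku Math. J. \textbf{24} (1972), 581--609.

\bibitem[Ou21]{ou} W.~Ou, \emph{Foliations whose first Chern class is nef}, arXiv:2105.10309.

\bibitem[Rot55]{rothstein} W.~Rothstein, \emph{Zur Theorie der analytischen Mannigfaltigkeiten im Raume von $n$ komplexen Ver\"anderlichen}, Math. Ann. \textbf{129} (1955), 96--138.

\bibitem[Siu74]{siu} Y.-T.~Siu, \emph{Techniques of extension of analytic objects}, Lecture Notes in Pure and Applied Mathematics, vol.~8, Marcel Dekker, 1974.

\bibitem[Zha06]{zhang} Q.~Zhang, \emph{Rational connectedness of log $\mathbb{Q}$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006), 131--142.

\end{thebibliography}

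\end{document}
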